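\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,url}
\usepackage[colorlinks=true]{hyperref}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}

\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\db}{\bar\partial}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Bun}{Bun}
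\DeclareMathOperator{\Br}{Br}

\title[A Lefschetz theorem for generalized theta functions]{Zero modes, higher-order poles, and a Lefschetz theorem for generalized theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the moduli space of semistable vector bundles of rank $r$ and arbitrary degree on a smooth complex projective curve of genus at least two, we prove that $k$ times the generalized theta divisor is very ample for every $k\geq 2r+1$. The embedding includes the singular points. This extends the theorem of Lefschetz from Jacobians to all ranks and settles the very ampleness conjecture of Popa. We regard a tangent vector as a coupling between stable layers and recover it from the most singular term of a Grushin problem.
\end{abstract}

\maketitle

\section{Introduction}

We consider the moduli space $U=U_C(r,d)$ of semistable bundles of rank $r$ and degree $d$ on a smooth complex projective curve $C$ of genus $g\geq2$. Put $\mu=d/r$ and $r_0=r/\gcd(r,d)$. A bundle $F$ on $C$ is said to have \emph{level} $k$ if
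\begin{equation}
\rank F=kr_0,\qquad \deg F=kr_0(g-1-\mu).
\end{equation}
For such an $F$ and any bundle $M$, the Riemann--Roch formula reads
\begin{equation}\label{eq:RR}
\chi(M\otimes F)=-k\,\delta(M),\qquad \delta(M):=r_0(\mu\rank M-\deg M)\in\mathbb Z .
\end{equation}
If $E$ has slope $\mu$, the operator $\db$ on $E\otimes F$ therefore has index zero. We call $F$ \emph{orthogonal} to $E$ when this operator is invertible.

The determinant of cohomology gives a section $\theta_F$ of a line bundle on $U$, which is non-zero at $[E]$ exactly when $F$ is orthogonal to $E$. By Drezet--Narasimhan \cite{DN}, the line bundle depends only on $k$ and on $\Lambda=\det F$ (see also \cite[\S3]{Popa}). We denote it by $\mathscr L_{k,\Lambda}$. A \emph{generalized theta divisor} $\Theta$ is the divisor of a non-zero $\theta_{F_0}$ with $F_0$ of level one, and then $\cO(k\Theta)=\mathscr L_{k,(\det F_0)^k}$.

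\begin{rem}
When $r=1$, the space $U$ is the Jacobian and $\Theta$ is the Riemann theta divisor. Lefschetz's theorem says that $\cO(k\Theta)$ is very ample for $k\geq3$, and this fails for $k=2$.
\end{rem}

Popa \cite[\S7.5]{Popa} conjectured that on $U_C(r,0)$ the same conclusion holds for $k\geq 2r+1$. Our main result establishes this in every degree.

\begin{theo}\label{thm:main}
Let $k\geq 2r+1$, and let $\Lambda$ be a line bundle of degree $kr_0(g-1-\mu)$. The sections $\theta_F$, with $F$ of level $k$ and determinant $\Lambda$, have the following properties:
\begin{enumerate}
\item\label{part1} they have no common zero on $U$;
\item\label{part2} they separate the points of $U$;
\item\label{part3} they separate Zariski tangent vectors at every point of $U$, smooth or singular.
\end{enumerate}
Consequently $\cO(k\Theta)$ is very ample on $U_C(r,d)$ for $k\geq2r+1$.
\end{theo}

By restriction, the $k$-th power of the ample generator of the Picard group is very ample, in the same range, on the moduli spaces with fixed determinant. The bound is sharp for $r=1$; we do not claim that it is sharp in higher rank.

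The closest earlier result is due to Esteves--Popa \cite{EP}. For $k\geq r^2+r$ they obtain an injective morphism which is an embedding on the stable locus. Theorem \ref{thm:main} lowers the bound to the conjectured one and also covers the strictly semistable points.

\smallsection{The mechanism}
We use a Grushin expansion, as in the work of Li--Yang \cite{LY} on twisted multilayer graphene. They study a $\db$-operator made of several layers coupled by tunnelling. The coupling does not move the spectrum, but it creates a Jordan chain running through the layers. A Grushin problem exhibits this chain as a single term of a Neumann series, whose coefficient is a pairing with a zero mode of the adjoint operator. The pairing is non-zero unless there is a flat band \cite[Lemmas 4.1 and 4.2]{LY}.

In our setting the layers are the stable summands of a polystable bundle, the tunnelling is given by extension classes, and $F$ plays the role of the quasi-momentum. A flat band is a base point. A tangent vector assigns a number to each closed chain through the layers. We let $F$ approach a bundle at which the layers have zero modes, so that the longest chains produce the highest pole of the Neumann series. Its coefficient is again built from pairings of zero modes. Most of the work lies in showing that these zero modes are non-degenerate, which we do when the level is a prime larger than the rank.

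\smallsection{Background and related works}
Faltings \cite{Fal} showed that every semistable bundle is orthogonal to some bundle, while Raynaud \cite{Ray} had found examples for which level one is not enough. Effective bounds for base point freeness were given by Le Potier \cite{LeP}, Popa \cite{Popa01} and Popa--Roth \cite{PR}, the last being $k\geq\lfloor r^2/4\rfloor$ for trivial determinant. Separation by theta functions of large level was studied by Esteves \cite{Est} and \'Alvarez-C\'onsul--King \cite{AK}. In rank two with trivial determinant, very ampleness at level one on non-hyperelliptic curves is due to Brivio--Verra \cite{BV} and van Geemen--Izadi \cite{vGI}. General results on adjoint linear systems, such as the recent freeness theorem of Han \cite{Han}, give bounds that grow with the dimension, and hence with $g$. The surveys \cite{Bea,Popa} describe the subject in detail.

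Several of our tools have earlier sources. The first-order obstruction \eqref{eq:first} is used by Raynaud \cite{Ray} and Green--Lazarsfeld \cite{GL}. Divisibility coming from a division algebra was applied to spaces of matrices by Ivanyos--Qiao--Subrahmanyam \cite{IQS}, and led to the linear bound of Derksen--Makam \cite{DM}. Lemma \ref{lem:incompress} is the known incompressibility of Severi--Brauer varieties \cite{Kar,KM}. Lemma \ref{lem:graph} uses MacPherson's graph construction \cite[\S18.1]{Ful}.

\smallsection{Structure of the paper}
Section \ref{sec:generic} collects the symmetries of the generic bundle of level $k$ and the restrictions they place on zero modes. In Section \ref{sec:modes} we construct non-degenerate zero modes in prime level (Theorem \ref{thm:modes}). Section \ref{sec:points} sets up the Grushin problem and proves parts \eqref{part1} and \eqref{part2} of Theorem \ref{thm:main}. Part \eqref{part3} is proved in Section \ref{sec:tangent}.

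\section{Generic bundles}\label{sec:generic}

Until Corollary \ref{cor:test}, only the slope $\mu$ is fixed, and $r$ is the rank of the bundle $E$ under discussion. We write $\omega$ for the canonical bundle and $N=kr_0$. Projective spaces parametrize lines. The stack $\Bun_k$ of bundles of level $k$ is smooth and irreducible, and its determinant map is smooth with irreducible fibres. The substitution
\begin{equation}\label{eq:dual}
(E,F)\longmapsto(E^*,F^*\otimes\omega)
\end{equation}
changes the sign of $\mu$, preserves the level, and exchanges $H^0$ with the dual of $H^1$.

\subsection{Symmetries of the generic bundle}
Let $\KK$ be the function field of the moduli space of stable bundles of level $k$. Let $\KK'$ be a finitely generated extension of $\KK$, with algebraic closure $\Omega$. The generic point is represented by a stable bundle $F$ on $C_\Omega$, the \emph{generic bundle}.

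Every Galois conjugate of $F$ is isomorphic to $F$, and the isomorphism is unique up to a scalar. These isomorphisms form an extension of $\operatorname{Gal}(\Omega/\KK')$ by $\Omega^*$. Its class $\beta\in\Br(\KK')$ is the obstruction to defining $F$ over $\KK'$. For $z\in C$, the space $\PP(F_z)$ descends to a Severi--Brauer variety over $\KK$, which has a $\KK'$-point if and only if $\beta$ vanishes over $\KK'$.

The order of $\beta$ in $\Br(\KK)$ is $\gcd(\rank F,\deg F)=k$; see \cite[\S5]{DN} and \cite[\S6]{Hof}. We call $\KK'$ \emph{admissible} if the order is still $k$ in $\Br(\KK')$. Purely transcendental extensions are admissible. If $k$ is prime, admissibility just means $\beta\neq0$.

A \emph{module of weight $w$} over $\KK'$ is a finite-dimensional $\Omega$-vector space $V$ with a continuous semilinear action of the above extension, in which $\Omega^*$ acts by the $w$-th power. For a bundle $E$ defined over $\CC$, the spaces $F_z$ and $H^i(E\otimes F)$ have weight one, and so do their invariant subspaces. The top exterior power of $V$ shows that $(w\dim V)\beta=0$. Thus
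\begin{equation}\label{eq:div}
k\mid w\dim V\qquad\text{if $\KK'$ is admissible.}
\end{equation}

We draw two consequences. The first is known \cite{Kar,KM}, and we include a short proof.

\begin{lemm}\label{lem:incompress}
Let $k=p$ be prime and $P=\PP(F_z)$. Suppose that $\KK'$ has transcendence degree less than $p-1$ over $\KK$, and is contained in a finite extension of $\KK(P)$ of degree prime to $p$. Then $\KK'$ is admissible.
\end{lemm}

\begin{proof}
If not, $P$ has a $\KK'$-point. Together with the generic point of $P$, it defines an integral $\KK$-subvariety $\Gamma\subset P\times P$. The first projection of $\Gamma$ is generically finite of degree prime to $p$, and the second has image of dimension at most $p-2$.

Put $\chi(a,b)=\chi(\Gamma_{\overline\KK},\cO(a,b))$. The cohomology groups have weight $-a-b$, so \eqref{eq:div} gives $p\mid\chi(a,b)$ whenever $p\nmid a+b$. For fixed $a$, the polynomial $\chi(a,b)$ has degree at most $p-2$ in $b$. Its $(p-1)$-st difference vanishes, and modulo $p$ this says that $\sum_{j=0}^{p-1}\chi(a,b+j)\equiv0$. Hence $p\mid\chi(a,b)$ for all $a,b$. But the $(N-1)$-st difference of $\chi(a,0)$ is the degree of the first projection, a contradiction.
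\end{proof}

\begin{lemm}\label{lem:expand}
Let $\KK'$ be admissible and let $E$ be a bundle defined over $\CC$. Let $\cK\neq0$ be a module of weight one consisting of rational maps $F^*\to E$. Let $M\subset E_\Omega$ be the subbundle generically spanned by their images, and put $\rho=\rank M$. If $\cV$ is any finite-dimensional space of rational maps from $M$ to a bundle $W$ on $C_\Omega$, then the span $\cV\cK$ of the compositions satisfies
\[
\dim\cV\cK\geq\lambda\dim\cV,\qquad\lambda:=k/\rho .
\]
\end{lemm}

\begin{proof}
Take a complex point $z\in C$ at which $\cK$ is regular and spans $M_z$. For a subspace $A\subset M_z^*$, contraction gives a subspace $A\cK\subset F_z$. The function
\[
f(A)=\dim A\cK-\lambda\dim A
\]
satisfies $f(A+A')+f(A\cap A')\leq f(A)+f(A')$. It therefore has a largest minimizer $A$, which is Galois invariant. If $f(A)<0$, then $A\neq0$, so $A\cK$ is a non-zero module of weight one. By \eqref{eq:div}, $\dim A\cK\geq k\geq\lambda\dim A$, which is absurd. So $f\geq0$.

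Evaluating at such points $z_j$ and applying linear forms on $W_{z_j}$, we obtain finitely many maps $\pi_j:\cV\to M_{z_j}^*$ with no common kernel, and corresponding maps $\pi_j':\cV\cK\to F_{z_j}$. Set $\cV_j=\bigcap_{i<j}\ker\pi_i$ and $A_j=\pi_j(\cV_j)$. The space $\cV_j\cK$ is killed by $\pi'_i$ for $i<j$, and $\pi_j'$ maps it onto $A_j\cK$. Hence
\[
\dim\cV\cK\geq\sum_j\dim A_j\cK\geq\lambda\sum_j\dim A_j=\lambda\dim\cV.\qedhere
\]
\end{proof}

\subsection{Zero modes that persist under deformation}
For a bundle $M$ we use the identifications
\[
H^0(M\otimes F)=\Hom(F^*,M),\qquad H^1(M\otimes F)^*=\Hom(M,F^*\otimes\omega).
\]
For $s$ in the first space and $t$ in the second, the composition $ts$ lies in $H^0(\End F^*\otimes\omega)$, the dual of the deformation space $H^1(\End F)$. The zero mode $s$ survives to first order in the direction $X\in H^1(\End F)$ when the first equation of a Jordan chain, $\db s_1=-Xs$, can be solved. Equivalently,
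\begin{equation}\label{eq:first}
\langle X,ts\rangle=0\qquad\text{for all }t .
\end{equation}
Let $\Pi(M)$ be the span of all the products $ts$.

\begin{lemm}\label{lem:first}
Let $F$ be the generic bundle. Let $\mathcal Q$ be a complex scheme of finite type parametrizing bundles on $C$, and let $M$ be the bundle given by $q\in\mathcal Q(\Omega)$. If the coordinates of $q$ generate a field of transcendence degree $e$ over $\KK$, then
\[
\dim\Pi(M)\leq\dim T_q\mathcal Q-e .
\]
\end{lemm}

\begin{proof}
Let $\partial$ be a $\CC$-derivation of $\Omega$. Base change along $1+\varepsilon\partial:\Omega\to\Omega[\varepsilon]/(\varepsilon^2)$ deforms $F$, $q$ and every zero mode simultaneously. The resulting vectors $X_\partial\in H^1(\End F)$ and $q_\partial\in T_q\mathcal Q$ are linear in $\partial$. Every $X$ occurs, because $F$ is generic.

If $q_\partial=0$, then $X_\partial$ annihilates $\Pi(M)$ by \eqref{eq:first}. So $q_\partial\mapsto X_\partial|_{\Pi(M)}$ is a well-defined surjection from a subspace of $T_q\mathcal Q$ onto $\Pi(M)^*$. The derivations over $\KK$ contribute an $e$-dimensional subspace of its kernel.
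\end{proof}

The next statement is auxiliary. We prove it because the quadratic bounds cited in the introduction do not suffice for our argument.

\begin{prop}\label{prop:vanish}
If $E$ is semistable of slope $\mu$ and rank $r<2k$, then a general bundle of level $k$ is orthogonal to $E$.
\end{prop}

\begin{proof}
Suppose that $\cK=H^0(E\otimes F)\neq0$ for the generic bundle. Let $M,\rho,\lambda$ be as in Lemma \ref{lem:expand}, and put $Q=E/M$. Since $\delta(M)\geq0$, the number $m=h^1(M\otimes F)$ is positive. Since $H^0(M\otimes F)=H^0(E\otimes F)$, we have $h^0(Q\otimes F)\leq m$. Apply Lemma \ref{lem:expand} twice, and Lemma \ref{lem:first} to the Quot scheme of $E$:
\[
\lambda m\leq\dim\Pi(M)\leq\dim\Hom(M,Q)\leq h^0(Q\otimes F)/\lambda\leq m/\lambda .
\]
Thus $\rho\geq k$. By \eqref{eq:dual}, the subbundle of $E^*$ spanned by $H^1(E\otimes F)^*$ also has rank at least $k$. Lemma \ref{lem:first}, with $\mathcal Q$ a point, gives $\Pi(E)=0$. The two subbundles therefore annihilate each other, and $r\geq2k$.
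\end{proof}

Fix distinct points $x,y\in C$ and a local coordinate at $y$. If $F$ is orthogonal to $E$, then for $u\in E_y$ and $v\in F_y$ there is a unique section $\psi_{u,v}$ of $E\otimes F(y)$ with polar part $u\otimes v$. The entries of the Green function are the linear maps
\begin{equation}
S_{\xi,u}:F_y\to F_x,\qquad S_{\xi,u}v=(\xi\otimes1)\psi_{u,v}(x),\qquad\xi\in E_x^* .
\end{equation}

\begin{prop}\label{prop:green}
Let $E$ be stable of slope $\mu$ and rank $r<k$, and let $F$ be the generic bundle. Let $T\subset\PP(E_y)\times\PP(E_x^*)$ be an integral $\KK$-subvariety such that $\dim T\geq r-2$ and $\KK(T)$ is admissible. Then $S_{\xi,u}\neq0$ at the generic point $(u,\xi)$ of $T$.
\end{prop}

\begin{proof}
Assume that $S_{\xi,u}=0$. Over $\KK(T)$, the space $\cK=\{\psi_{u,v}:v\in F_y\}$ has weight one and dimension $N$. Let $M,\rho,\lambda$ be as in Lemma \ref{lem:expand}, and put $Q=E/M$ and $\delta=\delta(M)\geq0$. Note that $u\in M_y$ and $\lambda>1$.

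Let $M^+\subset M(y)$ consist of the sections whose polar part is a multiple of $u$. Let $M'\subset M^+$ consist of those whose value at $x$ is killed by $\xi$. Put $\kappa=0$ if $\xi$ vanishes on $M_x$, and $\kappa=1$ otherwise. By assumption $H^0(M'\otimes F)=\cK$, so \eqref{eq:RR} gives
\[
h^1(M'\otimes F)=k\delta+\kappa N .
\]

Consider the scheme of triples $(M,[u],[\xi])$ with $u\in M_y$ and with the given value of $\kappa$. It is smooth over an open subset of the Quot scheme, of relative dimension $r-2+\kappa\rho$. Lemmas \ref{lem:expand} and \ref{lem:first} yield
\[
\lambda(k\delta+\kappa N)\leq\dim\Pi(M')\leq\dim\Hom(M,Q)+\kappa\rho .
\]
The subspace $\Hom(M^+,Q)$ has codimension at most $r-\rho$ in $\Hom(M,Q)$. Its compositions with $\cK$ lie in $H^0(Q\otimes F)$, which has dimension $k\delta$ because $F$ is orthogonal to $E$. Using Lemma \ref{lem:expand} once more,
\[
\lambda(k\delta+\kappa N)\leq k\delta/\lambda+r-\rho+\kappa\rho .
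\]
If $\kappa=1$, this gives $N\leq r$. If $\kappa=0$, then $M\neq E$, so $\delta\geq1$ by stability, and we get $k^2/\rho\leq r$. Both conclusions contradict $k>r$.
\end{proof}

\section{Generic existence of non-degenerate zero modes}\label{sec:modes}

Proposition \ref{prop:vanish} says that zero modes occur only along a divisor in $\Bun_k$. In prime level we can describe them at its general point.

\begin{theo}\label{thm:modes}
Let $E$ be stable of slope $\mu$ and rank $r$, and let $p>r$ be a prime. There is an irreducible divisor $\mathscr D\subset\Bun_p$, on which the determinant map is dominant, such that for a general $F\in\mathscr D$
\[
H^0(E\otimes F)=\CC s,\qquad H^1(E\otimes F)^*=\CC t,
\]
where $s:F^*\to E$ is surjective and $t:E\to F^*\otimes\omega$ is injective on every fibre.

Moreover, if $E'\not\cong E$ is stable of slope $\mu$ and rank less than $p$, then a general $F\in\mathscr D$ is orthogonal to $E'$.
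\end{theo}

We need a lemma comparing the kernels and the cokernels of a matrix of linear forms. For a subvariety $Y$ of a product of two projective spaces, with hyperplane classes $H$ and $H'$, the numbers $\int_YH^iH'^j$ with $i+j=\dim Y$ are called its \emph{bidegrees}.

\begin{lemm}\label{lem:graph}
Let $V,W$ be vector spaces over a field $\LL$, with $\dim W=r$. Let $\Psi:V\otimes\cO\to W\otimes\cO(1)$ be a map on a projective space $\PP$ over $\LL$, and put
\[
\mathscr Y=\{(u,\xi)\in\PP\times\PP(W^*):\xi\circ\Psi_u=0\}.
\]
Let $\Sigma\subset\PP$ be an integral subvariety on which $\Psi$ has generic rank $\rho<r$, with $e=\dim\Sigma\geq\rho-1$. Let $\widetilde\Sigma\to\Sigma$ be a projective birational map on which the generic kernel of $\Psi$ extends to a subbundle of $V\otimes\cO$, with quotient $\mathcal I$. Then
\begin{equation}\label{eq:number}
\int_{\widetilde\Sigma}c_{\rho-1}(\mathcal I)\,H^{e-\rho+1}
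\end{equation}
is an integer combination of bidegrees of integral $\LL$-subvarieties of $\mathscr Y$ of dimension at least $r-2$.
\end{lemm}

\begin{proof}
The map $\Psi$ induces $\varphi:\mathcal I\to W(1)$. Let $\mathbb G\to\widetilde\Sigma$ be the Grassmann bundle of $\rho$-planes in $\mathcal I\oplus W(1)$, with tautological bundle $\zeta$. Take the closure in $\mathbb G\times\PP^1$ of the graphs of $z\varphi$, $z\in\mathbb A^1$. Its fibre over $0$ is $\widetilde\Sigma$, with $\zeta=\mathcal I$, and is rationally equivalent to its fibre over $\infty$. Thus \eqref{eq:number} is an integer combination of the numbers
\[
\int_Zc_{\rho-1}(\zeta)H^{e-\rho+1},
\]
where $Z$ runs over the components of the fibre over $\infty$.

For a local section $f$ of $\mathcal I$, the vector $(f/z,\varphi f)$ lies in the graph of $z\varphi$. Hence $\zeta$ contains $0\oplus\operatorname{im}\Psi$ at every point of $Z$. Let $\rho'\leq\rho$ be the generic rank of $\Psi$ on $Z$. After a birational modification of $Z$, the generic image of $\Psi$ extends to $\mathcal M(1)$, where $\mathcal M\subset W\otimes\cO$ is a subbundle of rank $\rho'$. By continuity, $\mathcal M(1)$ contains $\operatorname{im}\Psi$ everywhere and is a subbundle of $\zeta$. The quotient $\zeta'=\zeta/\mathcal M(1)$ has rank $\rho-\rho'$.

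Expand $c(\zeta)=c(\mathcal M(1))c(\zeta')$. Only the classes $c_i(\zeta')\cap[Z]$ with $i\leq\rho-\rho'$ occur, and they have dimension $e-i\geq\rho'-1$. So it is enough to treat the numbers
\[
\int_{Z'}c_j(\mathcal M^*)H^{\dim Z'-j}
=\int_{\PP(\mathcal M^\perp|_{Z'})}H'^{\,r-\rho'-1+j}H^{\dim Z'-j}
\]
for integral $Z'\subset Z$ with $\dim Z'\geq\rho'-1$. The equality holds because $c(\mathcal M^\perp)^{-1}=c(\mathcal M^*)$. The variety $\PP(\mathcal M^\perp|_{Z'})$ maps to $\mathscr Y$ and has dimension at least $r-2$. The projection formula completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modes}]
\emph{Step 1: the divisor.}
Let $k=p$. For $v\in\PP(F_y)$ and $\ell\in\PP(F_x^*)$, let $F_{v,\ell}\subset F(y)$ consist of the sections whose polar part is a multiple of $v$ and whose value at $x$ is killed by $\ell$. This bundle again has level $p$. The stack of triples $(F,v,\ell)$ is a $\PP^{N-1}\times\PP^{N-1}$-bundle over $\Bun_p$ in two ways, through $F$ and through $F_{v,\ell}$.

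Let $F$ be the generic bundle. By Proposition \ref{prop:vanish} it is orthogonal to $E$, and
\[
H^0(E\otimes F_{v,\ell})=\{\psi_{u,v}:B(v,\ell)u=0\},\qquad B(v,\ell)u:=(1\otimes\ell)\psi_{u,v}(x).
\]
Here $B(v,\ell):E_y\to E_x$ is bilinear in $(v,\ell)$. The generic $F_{v,\ell}$ is also orthogonal to $E$, so $\det B$ is a non-zero form of bidegree $(r,r)$.

Choose an integral component $D$, over $\KK$, of $\{\det B=0\}$, and let $(a,a')$ be the bidegree of its equation. That equation spans a module of weight $a'-a$. Since $0\leq a,a'\leq r<p$, it follows from \eqref{eq:div} that
\begin{equation}\label{eq:a}
1\leq a=a'<p .
\end{equation}
Under $(F,v,\ell)\mapsto F_{v,\ell}$, the closure of $D$ is the inverse image of an irreducible divisor $\mathscr D\subset\Bun_p$. The determinant is dominant on $\mathscr D$, because $\det F_{v,\ell}=(\det F)(y-x)$.

\emph{Step 2: the degree of $D$ as a Chern number.}
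Let $\LL$ be the function field of $\PP(F_y)$ over $\KK$. Both $F$ and a vector $v$ representing the generic point are defined over $\LL$. The generic fibre $D_\LL\subset\PP(F_x^*)$ is an integral hypersurface of degree $a$.

Let $m$ be the generic corank of $B$ on $D_\LL$. Let $\mathscr X\subset\PP(F_x^*)\times\PP(E_y)$ be the closure of the bundle $\PP(\ker B)$ over the open part of $D_\LL$ where the corank is $m$. It is integral of dimension $N+m-3$. Let $\Sigma$ be its image in $\PP(E_y)$, and let $\rho$ be the generic rank on $\Sigma$ of
\[
\Psi_u:F_x^*\to E_x,\qquad\Psi_u\ell=B(v,\ell)u .
\]

The closure $\mathscr X'$ of $\PP(\ker\Psi)$ over the rank $\rho$ part of $\Sigma$ is irreducible and contains $\mathscr X$. Its image in $\PP(F_x^*)$ contains $D_\LL$ and lies in $\{\det B=0\}$, so it equals $D_\LL$. The generic point of $\mathscr X'$ therefore belongs to $\mathscr X$, and $\mathscr X'=\mathscr X$. In particular $\dim\Sigma=\rho+m-2$.

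In the notation of Lemma \ref{lem:graph}, $\mathscr X$ is birational to the zero locus of $\cO(-1)\to\mathcal I$ in $\PP(F_x^*)\times\widetilde\Sigma$. This locus has class $\sum_jc_j(\mathcal I)h^{\rho-j}$, where $h$ is the hyperplane class of $\PP(F_x^*)$. Therefore
\begin{equation}\label{eq:degree}
a=\int_{\mathscr X}h^{N-2}H^{m-1}=\int_{\widetilde\Sigma}c_{\rho-1}(\mathcal I)H^{m-1}.
\end{equation}

\emph{Step 3: $\rho=r$.}
Suppose that $\rho<r$. By \eqref{eq:a}, \eqref{eq:degree} and Lemma \ref{lem:graph}, there is an integral $\LL$-variety
\[
Y\subset\{(u,\xi)\in\PP(E_y)\times\PP(E_x^*):S_{\xi,u}v=0\},\qquad\dim Y\geq r-2,
\]
with a bidegree $\int_YH^iH'^j$ prime to $p$. Let $T$ be the closure of the image of $Y$ in the $\KK$-variety $\PP(E_y)\times\PP(E_x^*)$. Then $\dim T\geq r-2$. Choose a dense open set $T^0\subset T$ on which $S_{\xi,u}$ has constant rank $\sigma$. If $\beta$ vanishes over $\KK(T)$, shrink $T^0$ so that $\beta$ vanishes over all its residue fields.

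A general product of complex linear subspaces $\PP^{r-1-i}\times\PP^{r-1-j}$ meets $Y$ in a finite scheme of degree $\int_YH^iH'^j$ lying over $T^0$. One of its points has degree prime to $p$ over $\LL$. Let $T'\subset T$ be the closure of the image of this point. It lies in the product of linear subspaces, so $\dim T'\leq r$.

If $\dim T'=r$, then $T'$ is that product, and $\KK(T')$ is purely transcendental over $\KK$. Otherwise $\dim T'<p-1$, and Lemma \ref{lem:incompress} applies. In both cases $\KK(T')$ is admissible. By the choice of $T^0$, so is $\KK(T)$.

The image of $S_{\xi,u}$ has weight one, so $p\mid\sigma$. On the other hand, the point $[v]$ has transcendence degree $N-1$ over $\KK$, and lies in $\PP(\ker S_{\xi,u})$ at the generic point of $T'$. This gives
\[
N-1\leq\dim T'+N-1-\sigma,
\]
so $\sigma\leq r<p$. Hence $\sigma=0$, contrary to Proposition \ref{prop:green}.

\emph{Step 4: conclusion.}
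From now on $F$ is a general complex point of $\mathscr D$. By Step 3 there is a generically surjective $s:F^*\to E$, so the map $t\mapsto ts$ is injective. Zero modes persist along $\mathscr D$, so by \eqref{eq:first} every $ts$ is conormal to $\mathscr D$. The conormal space is a line, and it follows that $h^0(E\otimes F)=h^1(E\otimes F)=1$. Since $F$ is general, every nearby bundle with a zero mode belongs to $\mathscr D$.

To see that $s$ is surjective everywhere, it now suffices to deform $(F,s)$ to a surjective pair. Near each point where $s$ drops rank, choose holomorphic frames and replace $s$ by $s'=s+\chi c$. Here $c$ is a small constant matrix and $\chi$ is a cutoff equal to one near the point. Matrices of size $r\times N$ and rank less than $r$ have codimension $N-r+1\geq2$, so $s'$ is surjective everywhere for almost every small $c$. A right inverse of $s'$ on the support of $\db\chi$ gives a small $(0,1)$-form $\gamma$ with $s'\gamma=\db s'$. Then $s'$ is holomorphic for the structure $\db+\gamma$ on $F^*$.

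The substitution \eqref{eq:dual} interchanges $(y,v)$ and $(x,\ell)$ in Step 1 and preserves $D$. The same argument thus shows that $t$ is injective on every fibre.

Finally, suppose that the general $F\in\mathscr D$ is not orthogonal to $E'$. Then $D$ is also a component of the divisor attached to $E'$ in Step 1, and we obtain a surjective $s'$ and a fibrewise injective $t'$ for $E'$. Both $ts$ and $t's'$ span the conormal line of $\mathscr D$, so they have the same image. This image is isomorphic to $E$ and to $E'$, a contradiction.
\end{proof}

We return to the notation of Theorem \ref{thm:main} and assemble the bundles on which the theta functions will be tested.

\begin{corr}\label{cor:test}
Let $E_1,\dots,E_h$ be pairwise non-isomorphic stable bundles of slope $\mu$ and ranks $r_1\geq\dots\geq r_h$. Let $n_i\geq1$ satisfy $\sum n_ir_i\leq r$, and let $k\geq2r+1$. There is a bundle
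\[
F_*=F_1^{\oplus n_1}\oplus\dots\oplus F_h^{\oplus n_h}\oplus F',\qquad F'\neq0,
\]
of level $k$ and determinant $\Lambda$ such that:
\begin{enumerate}
\item[(a)] the pair $(E_i,F_i)$ has zero modes as in Theorem \ref{thm:modes};
\item[(b)] $F_i$ is orthogonal to $E_j$ for $j>i$, and $F'$ is orthogonal to all the $E_j$;
\item[(c)] for each $j\geq1$, a general small deformation of $\bigoplus_{i>j}F_i^{\oplus n_i}\oplus F'$ with fixed determinant is orthogonal to $E_1,\dots,E_h$.
\end{enumerate}
\end{corr}

\begin{proof}
There are primes $p_i$ with $r_i<p_i\leq\lceil3r_i/2\rceil$. For $r_i\geq25$ this follows from Nagura's theorem \cite{Nag}, which gives a prime between $r_i$ and $6r_i/5$. For $r_i\leq24$ it is checked on the primes up to $29$. In particular $p_i\leq2r_i$, and
\[
k':=k-\sum_in_ip_i\geq1+2r_1-\lceil3r_1/2\rceil>r_1/2 .
\]
Choose $F_i$ of level $p_i$ general in the divisor given by Theorem \ref{thm:modes}.

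By Proposition \ref{prop:vanish}, in each level at least $k'$ the determinants of the bundles orthogonal to $E_1,\dots,E_h$ form a dense open set. Choose $F_1$ last, with general determinant. Then all the line bundles $\Lambda\otimes\bigotimes_{i\leq j}(\det F_i)^{-n_i}$, $1\leq j\leq h$, lie in the corresponding open sets. The case $j=h$ provides $F'$, of level $k'$. Property (c) follows because the stack of bundles with fixed rank and determinant is irreducible.
\end{proof}

\section{The Grushin problem and separation of points}\label{sec:points}

This section contains the proofs of parts \eqref{part1} and \eqref{part2} of Theorem \ref{thm:main}. We first write the theta functions locally as finite determinants. For Grushin problems in general, see \cite[Appendix C]{DZ}.

A point of $U$ is represented by $E=\bigoplus_iE_i\otimes\CC^{n_i}$, with the $E_i$ stable and pairwise non-isomorphic. For each pair $i,j$, choose $(0,1)$-forms $\eta_\alpha$ representing a basis of $\Ext^1(E_i,E_j)$, and regard the indices $\alpha$ as arrows $i\to j$ of a quiver. Let $\mathsf R$ be the space of tuples $a=(a_\alpha)$ of linear maps $a_\alpha:\CC^{n_i}\to\CC^{n_j}$, and put
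\[
E_a=(E,\db+A),\qquad A=\sum_\alpha\eta_\alpha\otimes a_\alpha .
\]
This is a miniversal deformation of $E$, equivariant under $\mathsf G=\prod_i\operatorname{GL}(n_i)$.

Let $F_*$ have level $k$ and determinant $\Lambda$. Put $F_b=(F_*,\db+b)$, where $b$ runs over a small ball in a space of traceless forms representing $H^1(\End_0F_*)$. This family is versal among bundles with determinant $\Lambda$.

Let $D_i(b)$ be the $\db$-operator of $E_i\otimes F_b$, acting from the first Sobolev space to $L^2$. Put $m_i=h^0(E_i\otimes F_*)$. Choose $R_{i,+}$ identifying the kernel of $D_i(0)$ with $\CC^{m_i}$, and $R_{i,-}$ identifying $\CC^{m_i}$ with a complement of its range. For small $b$ there is a holomorphic inverse
\[
\begin{pmatrix}D_i(b)&R_{i,-}\\R_{i,+}&0\end{pmatrix}^{-1}
=\begin{pmatrix}G_i(b)&G_i^+(b)\\G_i^-(b)&Y_i(b)\end{pmatrix}.
\]
The maps $G_i^\pm$ identify the right and left null spaces of $Y_i(b)$ with $H^0(E_i\otimes F_b)$ and $H^1(E_i\otimes F_b)^*$. We have $Y_i(0)=0$. Up to sign, the entries of $dY_i(0)$ are the linear forms $X\mapsto\langle X,ts\rangle$ of \eqref{eq:first}.

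Write $G=\bigoplus_iG_i\otimes1_{n_i}$, and define $G^\pm$ in the same way. The effective matrix for $E_a\otimes F_b$ is given by the Neumann series
\begin{equation}\label{eq:neumann}
Y(a,b)=\bigoplus_iY_i(b)\otimes1_{n_i}+\sum_{q\geq1}(-1)^qG^-A(GA)^{q-1}G^+ .
\end{equation}
This matrix computes the cohomology of the family. After trivializing $\mathscr L_{k,\Lambda}$ near $[E]$ and normalizing $\theta_{F_b}$ holomorphically in $b$, we therefore have
\begin{equation}\label{eq:theta}
\theta_{F_b}([E_a])=e(a,b)\det Y(a,b),
\end{equation}
with $e$ holomorphic and nowhere zero.

\begin{proof}[Proof of part \eqref{part1}]
Write $k=k_1+k_2$ with $k_1,k_2>r/2$. By Proposition \ref{prop:vanish}, the determinants of the bundles of level $k_j$ orthogonal to $E$ form a dense open set. We can thus find two such bundles whose determinants have product $\Lambda$. Their direct sum $F$ satisfies $\theta_F([E])\neq0$.
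\end{proof}

By irreducibility of the stack of bundles with determinant $\Lambda$, it follows that none of the functions $\det Y_i(b)$ vanishes identically.

\begin{proof}[Proof of part \eqref{part2}]
Suppose that two distinct points $\bigoplus E_i^{\oplus n_i}$ and $\bigoplus E_i^{\oplus n_i'}$ are not separated; here some multiplicities may be zero. By \eqref{eq:theta}, for any $F_*$ the function
\begin{equation}\label{eq:ratio}
\prod_i\det Y_i(b)^{\,n_i-n_i'}
\end{equation}
extends holomorphically to a nowhere vanishing function near $b=0$.

Number the summands with $n_i\neq n_i'$ so that $E_1$ has the largest rank $r_1$. Take a prime $p$ with $r_1<p\leq\lceil3r_1/2\rceil$. Theorem \ref{thm:modes} gives $F_1$ of level $p$ and general determinant which is orthogonal to all these summands except $E_1$. Since $k-p>r_1/2$, there is a bundle $F'$ of level $k-p$ and determinant $\Lambda\otimes(\det F_1)^{-1}$ which is orthogonal to all of them.

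For $F_*=F_1\oplus F'$, the product \eqref{eq:ratio} is a unit times a non-zero power of $\det Y_1(b)$. As $\det Y_1(0)=0$, this is a contradiction.
\end{proof}

\section{Higher-order poles and separation of tangent vectors}\label{sec:tangent}

It remains to prove part \eqref{part3} of Theorem \ref{thm:main}. We keep the notation of Section \ref{sec:points} and use two known facts. By Luna's slice theorem, the family $E_a$ identifies the completed local ring of $U$ at $[E]$ with $\CC[[\mathsf R]]^{\mathsf G}$; see \cite{Las}. By Le Bruyn--Procesi \cite{LBP}, the ring $\CC[\mathsf R]^{\mathsf G}$ is generated by the functions
\[
\tr a_w=\tr(a_{\alpha_q}\cdots a_{\alpha_1}),
\]
where $w=(\alpha_1,\dots,\alpha_q)$, $q\geq1$, is a closed path in the quiver.

A tangent vector at $[E]$ is thus a derivation $\tau$ of this ring at the origin. It is determined by the numbers $\tau_w=\tau(\tr a_w)$. Only finitely many of them are non-zero, since the ring is graded and finitely generated.

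Assume, for a contradiction, that $\tau\neq0$ is killed by the differential of the morphism defined by the $\theta_F$. Let $1,\dots,h$ be the vertices visited by the paths with $\tau_w\neq0$, numbered in order of non-increasing rank. Take the bundle $F_*$ of Corollary \ref{cor:test} for these vertices and their multiplicities $n_i$.

\subsection{The longest chains}
Our assumption says that $\tau(\log\theta_{F_b})$ is independent of $b$ wherever it is defined. The function $\det Y(a,b)$ is $\mathsf G$-invariant, and hence so is $e(a,b)$. By \eqref{eq:theta}, $\tau(\log\det Y(\cdot,b))$ extends holomorphically to $b=0$.

Expand the logarithm using \eqref{eq:neumann}. The result is
\begin{equation}\label{eq:P}
\tau\big(\log\det Y(\cdot,b)\big)=P\big(b;Y_1(b)^{-1},\dots,Y_h(b)^{-1}\big),
\end{equation}
where $P(b;Z_1,\dots,Z_h)$ is a polynomial in the entries of the matrices $Z_i$, with coefficients holomorphic in $b$. Each term of $P$ is a multiple of some $\tau_w$, and each visit of $w$ to a vertex $i$ contributes either a factor $G_i$ or a factor $G_i^+Z_iG_i^-$.

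Let $\nu(w)\in\mathbb N^h$ count the visits of $w$ to each vertex. Let $\nu$ be the lexicographically largest value of $\nu(w)$ with $\tau_w\neq0$. Then $\nu_1\geq1$, and every term of $P$ has multidegree lexicographically at most $\nu$.

Let $P_j$ be the part of $P$ of degree $\nu_i$ in $Z_i$ for all $i\leq j$, with $P_0=P$. Then $P_{j-1}$ has degree at most $\nu_j$ in $Z_j$, and its part of that degree is $P_j$. In $P_h$ every visit carries a factor $Z_i$. If $Z_i=s_it_i$, with $s_i$ of size $m_i\times n_i$ and $t_i$ of size $n_i\times m_i$, we get
\begin{equation}\label{eq:top}
P_h=-\frac1{|\nu|}\sum_{\nu(w)=\nu}\tau_w\tr x_w,\qquad
x_\alpha:=t_jG_j^-\eta_\alpha G_i^+s_i\quad(\alpha:i\to j).
\end{equation}

\subsection{Successive residues}
We extract \eqref{eq:top} from \eqref{eq:P} one vertex at a time. For $0\leq j\leq h$, put
\[
\cZ_j=\{(b,s_1,t_1,\dots,s_j,t_j):Y_i(b)s_i=0,\ t_iY_i(b)=0\text{ for }i\leq j\}.
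\]
A point of $\cZ_j$ amounts to a bundle $F_b$ with holomorphic maps
\[
s:F_b^*\to E_{\leq j},\qquad t:E_{\leq j}\to F_b^*\otimes\omega,\qquad
E_{\leq j}:=\bigoplus_{i\leq j}E_i^{\oplus n_i}.
\]
The zero modes in Corollary \ref{cor:test}(a), one on each copy of $F_i$, define a base point over $b=0$. There $s$ is surjective, $t$ is fibrewise injective, and neither involves the summand $F'$. We regard $\cZ_j$ as a germ at this point.

\begin{lemm}\label{lem:strata}
For $1\leq j\leq h$ the following hold.
\begin{enumerate}
\item $\cZ_j$ is smooth. At each of its points, the map $t_j(dY_j)s_j$ from the tangent space of $\cZ_{j-1}$ to the $n_j\times n_j$ matrices is surjective.
\item On a dense subset of $\cZ_j$, the matrix $Y_j$ has corank $n_j$ and $Y_{j+1},\dots,Y_h$ are invertible.
\item The map $(x_\alpha)$, from $\cZ_h$ to the representations of dimension $(n_1,\dots,n_h)$ of the full subquiver on the vertices $1,\dots,h$, is a submersion.
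\end{enumerate}
\end{lemm}

\begin{proof}
(1) In bases adapted to $s_i$ and $t_i$, the equations say that $n_i$ rows and $n_i$ columns of $Y_i$ vanish. These are $2m_in_i-n_i^2$ equations for each $i$. We show that their differentials are independent at the base point.

Since $Y_i(0)=0$, the differentials involve only $db$. As $b$ is traceless, a linear relation between them has the form
\[
t's+ts'=\varpi\cdot1_{F_*^*},
\]
with $s':F_*^*\to E_{\leq j}$, $t':E_{\leq j}\to F_*^*\otimes\omega$ and $\varpi\in H^0(\omega)$. The diagonal block belonging to $F'$ gives $\varpi=0$. Since $t$ is injective, $s'$ vanishes on $\ker s$. Since $s$ is surjective, $s'=cs$ and $t'=-tc$ for some
\[
c\in\End E_{\leq j}=\bigoplus_{i\leq j}\mathfrak{gl}(n_i).
\]
Such relations only record that $n_i^2$ entries lie in both the rows and the columns. This proves independence, and hence smoothness.

The entries of $t_jY_js_j$ are among the equations of $\cZ_j$. So the surjectivity statement holds at the base point, and therefore nearby.

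(2) The conditions define the complement of an analytic subset of a smooth germ, so it is enough to satisfy them at points arbitrarily close to the base point. Keep the summands $F_i$, $i\leq j$, and their zero modes fixed, and deform the remaining summand as in Corollary \ref{cor:test}(c). Properties (a) and (b) then give the required coranks.

(3) The entries of the $x_\alpha$ are the Serre pairings of $st\in H^0(\End E_{\leq h}\otimes\omega)$ with a basis of $H^1(\End E_{\leq h})$. We must therefore realize any $\Phi\in H^0(\End E_{\leq h}\otimes\omega)$ as a first-order variation of $st$.

Choose a smooth map $\dot t$ with $s\dot t=\Phi$, and a smooth left inverse $t^\dagger$ of $t$. Put $\gamma=-(\db\dot t)\,t^\dagger$. Then
\[
s\gamma=0,\qquad\db\dot t+\gamma t=0 .
\]
Thus $s$ and $t+\varepsilon\dot t$ are holomorphic to first order for the structure $\db+\varepsilon\gamma$ on $F_*^*$. Adding a scalar form on the summand $F'^*$ makes $\gamma$ traceless and preserves both equations. By versality we obtain a tangent vector to $\cZ_h$ along which $st$ has derivative $\Phi$.
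\end{proof}

\begin{proof}[Proof of part \eqref{part3}]
We show by induction on $j\geq1$ that
\begin{equation}\label{eq:residue}
P_j\big(b;s_1t_1,\dots,s_jt_j,Y_{j+1}^{-1},\dots,Y_h^{-1}\big)=0
\end{equation}
on $\cZ_j$, wherever the inverses exist. It is enough to check this at a point as in Lemma \ref{lem:strata}(2).

By Lemma \ref{lem:strata}(1), there is a curve in $\cZ_{j-1}$ through the image of this point, with parameter $\varepsilon$, along which $t_j\dot Y_js_j=1$ at $\varepsilon=0$. The columns of $s_j$ and the rows of $t_j$ are bases of the two null spaces of $Y_j$. By the Schur complement formula, $Y_j$ is invertible for small $\varepsilon\neq0$, and
\[
\varepsilon Y_j^{-1}\longrightarrow s_jt_j\qquad(\varepsilon\to0).
\]
The matrices $Y_i^{-1}$, $j<i\leq h$, stay regular. Along the curve, the expression \eqref{eq:residue} with index $j-1$ vanishes if $j>1$. If $j=1$, it is bounded, by the holomorphic extension of \eqref{eq:P}. Multiply it by $\varepsilon^{\nu_j}$ and let $\varepsilon\to0$. Since $\nu_1\geq1$, we obtain \eqref{eq:residue} in both cases.

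Take $j=h$. By \eqref{eq:top} and Lemma \ref{lem:strata}(3), the polynomial $\sum_{\nu(w)=\nu}\tau_w\tr x_w$ vanishes on a non-empty open set, and hence identically. The matrices $x_\alpha$ have the same sizes as the $a_\alpha$, and the traces have integer coefficients. Conjugating the coefficients gives
\[
\sum_{\nu(w)=\nu}\overline{\tau_w}\,\tr a_w=0\qquad\text{in }\CC[\mathsf R]^{\mathsf G}.
\]
Applying $\tau$, we find $\sum_{\nu(w)=\nu}|\tau_w|^2=0$. This contradicts the choice of $\nu$.
\end{proof}

By parts \eqref{part1}--\eqref{part3}, the sections $\theta_F$ define a morphism on the projective variety $U$ which is injective on points and on Zariski tangent spaces. Such a morphism is a closed immersion, and Theorem \ref{thm:main} is proved.

\end{document}
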